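# The inverse period map for all elliptic K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Clingher, Malmendier and Williams proved Sakai's formula for the inverse period map of the 10-dimensional family of $\mathsf U\oplus\mathsf E_8(-1)$-polarized K3 surfaces. We determine the inverse period map for the whole 18-dimensional family of elliptic K3 surfaces with a section. The Weierstrass equation is the unique solution of an explicit differential system whose boundary values are two E-string curves. This gives, by a recursion, the complete Fourier–Jacobi expansion of every modular form for the even unimodular lattice of signature $(2,18)$. For a 13-dimensional subfamily we also give a finite formula, which reads the Weierstrass equation off the Hessian of one Borcherds product.

## 1. Results

### 1.1 What was known

An explicit inverse period map expresses the equation of a K3 surface in terms of its periods. Such maps were found in dimension 3 by Kumar [K] and Clingher–Doran [CD], in dimension 4 by Nagano–Shiga [NS], and for several families of dimension at most 10 by Clingher–Malmendier–Williams [CMW1, CMW2].

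For the 10-dimensional Hashimoto–Ueda family [HU], Sakai [S1] wrote the Weierstrass coefficients as polynomials in eleven Eisenstein series. He fixed 76 constants by requiring a degeneration to a rational elliptic surface, which turned out to be the E-string curve of [ES]. Theorem 3.7 of [CMW3] proves that his equation is the inverse period map.

To my knowledge, 10 is the largest dimension reached so far. The method uses a free ring of modular forms, and by Vinberg–Shvartsman [VS] these rings are not free in higher dimension. Beyond dimension 10 the following was known.

* For the 18-dimensional family, the period map identifies the ring of modular forms with a ring of invariants [OO, Theorem 7.9], [NU]. This is an existence statement and does not compute the identification. The degeneration to two rational elliptic surfaces describes it at the boundary [MV, CM].
* Wang–Williams [WW] found a free algebra of meromorphic modular forms on the 13-dimensional domain used in Theorem B below.

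### 1.2 Notation

Let $E_4,E_6$ be the normalized Eisenstein series, $\Delta=(E_4^3-E_6^2)/1728$, and $\Theta(\tau,z)$ the theta function of the lattice $\mathsf E_8$. For polynomials $F(t),G(t)$ of degrees at most $8,12$, put
$$X(F,G):\ y^2=4x^3-\frac{F}{12}x-\frac{G}{216},\qquad \Omega=\frac{dt\wedge dx}{4\pi^2 i\,y}.$$

When this is a K3 surface, the orthogonal complement of the section and the fibre is $T=\mathsf U^2\oplus\mathsf E_8(-1)^2$. Let $(e_1,e_1^*)$ and $(e_2,e_2^*)$ be hyperbolic bases of the two copies of $\mathsf U$. The period domain consists of the vectors
$$\omega(\tau,z,z',\rho)=e_1^*+\tau e_2^*+\rho e_2+(z,z')+\Big(\frac{z^2+z'^2}{2}-\tau\rho\Big)e_1$$
with $z,z'\in\mathsf E_8\otimes\mathbb C$, $\operatorname{Im}\tau>0$ and $2\operatorname{Im}\tau\operatorname{Im}\rho>|\operatorname{Im}z|^2+|\operatorname{Im}z'|^2$. Put $p=e^{2\pi i\rho}$. The Hashimoto–Ueda family is the locus $z'=0$.

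Give the coefficients of $F$ and $G$ weights $4$ and $6$. We use the following theorem of [OO]; see [NU, §2]. If $I$ is a joint $\mathrm{SL}_2$-invariant of $(F,G)$ of weight $k$, then
$$\widehat I([\Omega])=I(F,G)$$
defines a holomorphic modular form $\widehat I$ of weight $k$ for $\mathrm O^+(T)$, and $I\mapsto\widehat I$ is a ring isomorphism. Pairs that define K3 surfaces are stable [M], so the invariants determine the surface.

**Definition.** An *E-string pair* for $(\tau,z)$ is a pair of polynomials $a(r)=\sum_{n=0}^4a_nr^n$ and $b(r)=\sum_{n=0}^6b_nr^n$ with the following properties.

* **(E1)** We have $a_0=E_4(\tau)$ and $b_0=E_6(\tau)$, and $y^2=4x^3-ax/12-b/216$ defines a rational elliptic surface $R$. Its fibre at $r=0$ is $E_\tau=\mathbb C/(\mathbb Z+\tau\mathbb Z)$.
* **(E2)** The orthogonal complement of the section and the fibre in $\operatorname{Pic}R$ can be identified with $\mathsf E_8(-1)$ so that restriction to $\operatorname{Pic}^0E_\tau=E_\tau$ is $\lambda\mapsto\lambda\cdot z$.
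* **(E3)** The number $N=3E_6a_1-2E_4b_1$ equals $1728\,\Theta(\tau,z)$ and is nonzero.

Such pairs exist for general $(\tau,z)$. Indeed, every homomorphism $\mathsf E_8\to E_\tau$ is realized by blowing up nine points of a plane cubic. The pairs satisfying (E1) form an irreducible family with eight moduli, so a general $z$ comes from a general pair, which has $N\ne0$. Rescaling $r$ then gives (E3). Section 4 shows that the explicit Jacobi forms of Eguchi and Sakai give E-string pairs.

### 1.3 The main theorem

Put $D=f^3-g^2$. Let $u(f,g)$ and $v(f,g)$ be the power series centred at $(E_4(\tau),E_6(\tau))$ that take the values $u=1$, $v=0$ there and satisfy
$$\begin{aligned}8D\,\partial_fu&=2f^2u+fgv,&\qquad 12D\,\partial_gu&=-2gu-f^2v,\\ 4D\,\partial_fv&=-2gu-f^2v,&\qquad 6D\,\partial_gv&=2fu+gv.\end{aligned}\tag{1}$$
They exist and converge by Lemma 1. By (1), their coefficients lie in $\mathbb Q[E_4,E_6,\Delta^{-1}]$.

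On $\mathbb C[[r,s]]$ put $\theta=s\partial_s-r\partial_r$. For a series $h$, let $h_+$ be the sum of its terms $r^is^j$ with $j>i$. For unknown series $f,g\in\mathbb C[[r,s]]$, write $u_+=u(f,g)_+$ and $v_+=v(f,g)_+$, and consider the system
$$\boxed{\begin{aligned}s\partial_sf&=4f\,\theta u_+-u_+\theta f+2g\,\theta v_++\tfrac13v_+\theta g,\\ s\partial_sg&=6g\,\theta u_+-u_+\theta g+3f^2\theta v_++\tfrac34fv_+\theta f,\\ (f,g)|_{s=0}&=(a(r),b(r)),\qquad (f,g)|_{r=0}=(a'(s),b'(s)).\end{aligned}}\tag{2}$$
The primes on $a,b$ label a second pair of polynomials.

**Theorem A.** *Let $(a,b)$ and $(a',b')$ be E-string pairs for $(\tau,z)$ and $(\tau,z')$.*

1. *System (2) has a unique solution. Its coefficients are given by the recursion (6) below, and lie in $\mathbb Q[E_4,E_6,\Delta^{-1},a_n,b_n,a_n',b_n']$.*
2. *The expressions*
$$F=t^4f(t^{-1},\varepsilon t),\qquad G=t^6g(t^{-1},\varepsilon t)$$
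*are polynomials in $t$ of degrees at most $8$ and $12$, whose coefficients are convergent power series in $\varepsilon$. Set*
$$\varepsilon=\Delta(\tau)\,e^{2\pi i\rho}.$$
*For $\operatorname{Im}\rho$ large, $X(F,G)$ is a K3 surface, and it has a marking in which $[\Omega]=\omega(\tau,z,z',\rho)$.*
3. *For every invariant $I$, the series $I(F,G)$ is the Fourier–Jacobi expansion of $\widehat I(\tau,z,z',\rho)$. It converges for every $\rho$ such that $(\tau,z,z',\rho)$ lies in the period domain.*

Part 2 is exact: the parameters of the two rational surfaces are periods of the K3 surface, with no corrections in $\varepsilon$. Part 3 makes the inverse period map global. The proof does not use [CMW3] or any computer calculation.

### 1.4 A finite formula in dimension 13

Theorem A gives convergent series. For $\mathsf U\oplus\mathsf D_5(-1)$-polarized surfaces there is also a finite formula. The 10-dimensional families of [CMW3] have codimension three in this family.

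The period lattice is $T_5=\mathsf U\oplus K$, where $K=\mathsf U\oplus\mathsf D_{11}(-1)$. Write period vectors as $\omega(Z)=e^*+Z-\frac12\langle Z,Z\rangle e$, with $Z$ in the tube domain in $K\otimes\mathbb C$.

Borcherds' form $\Phi_{12}$ on $\mathrm{II}_{2,26}$ has weight 12 and has simple zeros exactly on the root hyperplanes [B]. The lattice $T_5$ embeds primitively in $\mathrm{II}_{2,26}$ with complement $(\mathsf D_5\oplus\mathsf E_8)(-1)$, and also with complement $\mathsf D_{13}(-1)$. In each case, divide $\Phi_{12}$ by the linear forms of the positive roots of the complement and restrict. This gives the quasi-pullbacks $\Psi_{152}$ and $\Psi_{168}$. They are modular forms of the indicated weights and of character $\det$ for the discriminant kernel [BKPS], [GHS, Theorem 8.2].

Take gradients and Hessians with respect to $\langle\,,\rangle$, and put
$$\sigma=\Big(\frac{\Psi_{152}}{\Psi_{168}}\Big)^{1/16},\qquad P=\sigma\operatorname{Hess}\sigma-\tfrac12\langle\nabla\sigma,\nabla\sigma\rangle\,\mathrm{Id},\qquad p_k=\operatorname{tr}P^k.$$
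Any local branch of $\sigma$ may be used. The matrix $P$ has size $13\times13$.

**Theorem B.** *For $Z$ in a dense open set, there is a unique monic polynomial $F$ of degree $6$ such that*
$$F'(P)\big(3\nabla p_2+(20P-2p_1)\nabla p_1\big)=96\,F(P)\,\nabla p_1.\tag{3}$$
*There is a unique monic $G$ of degree $9$ such that $3GF'-2FG'$ is a scalar multiple of $\det(t-P)$. The surface $X(F,G)$ is the $\mathsf U\oplus\mathsf D_5(-1)$-polarized K3 surface with period point $Z$.*

Here primes are derivatives in $t$. Both conditions are linear in the unknown coefficients.

**Sources of ideas.** The vector fields in Section 2 go back to Frobenius and Stickelberger. Splitting a Laurent series into two parts is the usual device in Lax equations and Schiffer variations. Shepherd-Barron [SB] showed that the ramification points of the $j$-map index an orthogonal basis of primitive $H^{1,1}$. Our use of critical values and Hessians in Section 5 is modelled on the Frobenius structures of K. Saito and Dubrovin [D].

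## 2. Two lemmas on periods

For $D=f^3-g^2\neq0$, let $\varphi=(\alpha,\beta)$ be the periods of $dx/(2\pi y)$ on $y^2=4x^3-fx/12-g/216$, over an oriented basis of cycles. Then
$$f=\alpha^{-4}E_4(\beta/\alpha),\qquad g=\alpha^{-6}E_6(\beta/\alpha),$$
and $(\alpha,\beta)$ are local coordinates on the $(f,g)$-plane. The vector fields
$$\ell=4f\partial_f+6g\partial_g,\qquad L=2g\partial_f+3f^2\partial_g$$
form a basis, since their determinant is $12D$.

By Ramanujan's identities, $L$ acts on homogeneous functions as $-6$ times the Serre derivative. The same identities give
$$\ell\varphi=-\varphi,\quad \ell L\varphi=L\varphi,\quad L^2\varphi=-\frac f4\varphi,\quad \alpha^2d(\beta/\alpha)=\frac{3g\,df-2f\,dg}{2\pi i\,D}.\tag{4}$$

For functions $f,g,U,V$ of $t$, and $\theta=t\partial_t$, define
$$\mathcal D(U,V)=\Big(4f\theta U-U\theta f+2g\theta V+\tfrac13V\theta g,\ \ 6g\theta U-U\theta g+3f^2\theta V+\tfrac34fV\theta f\Big).$$

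**Lemma 1.** *We have*
$$\theta\,(U\,\ell\varphi+V\,L\varphi)=d\varphi\big(\mathcal D(U,V)\big).\tag{5}$$
*Take the branch with $\varphi=(1,\tau)$ at $(E_4(\tau),E_6(\tau))$. Then $v=\frac{\pi i}{3}(\tau\alpha-\beta)$ and $u=Lv$ solve (1) with the required initial values. Moreover*
$$u\,\ell\varphi+v\,L\varphi=-(1,\tau),\qquad \mathcal D(u,v)=0.$$

*Proof.* For every tangent vector $(w_f,w_g)$ we have
$$d(L\varphi)(w_f,w_g)=d\varphi\big(\tfrac13w_g,\tfrac34fw_f\big),$$
because (4) verifies this on $\ell$ and on $L$. Together with $\ell\varphi=-\varphi$, this gives (5).

By (4), $\ell v=-v$, $Lv=u$, $\ell u=u$ and $Lu=-fv/4$. Solving for the partial derivatives gives (1). The last formula in (4) gives $u=1$ at the centre.

The Wronskian $vL\varphi-u\varphi$ is killed by $\ell$ and $L$, so it equals its value $-(1,\tau)$ at the centre. Now (5) gives $\mathcal D(u,v)=0$. ∎

Next let $\pi:X(F,G)\to\mathbb P^1$ vary in a holomorphic family of K3 surfaces with a fixed configuration of singular fibres, of types $\mathrm I_1$ or $\mathrm I_1^*$. Put $\mathbb V=R^1\pi_*\mathbb C$, and regard $\varphi=\varphi(F(t),G(t))$ as a section of the bundle $H^1(X_t,\mathbb C)$.

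A *primitive* of $\varphi\,dt$ over an open set $V\subset\mathbb P^1$ is a single-valued holomorphic section $A$ of this bundle, defined outside a finite subset of $V$, with $dA=\varphi\,dt$. Two primitives differ by a section of $\mathbb V$ over all of $V$, by the local invariant cycle theorem.

**Lemma 2.** *The Leray spectral sequence identifies $H^1(\mathbb P^1,\mathbb V)$ with the orthogonal complement of the section and the fibre components in $H^2(X,\mathbb C)$. Up to a universal sign, $2\pi i[\Omega]$ is the class of the Čech cocycle $A_V-A_{V'}$ formed from any local primitives of $\varphi\,dt$. The derivative of $2\pi i[\Omega]$ along the family is obtained in the same way from any local primitives of $\delta\varphi\,dt$.*

*Proof.* The first statement is standard. Over a small disc $V$, the form $\Omega$ is exact, because it vanishes on the fibre components. Write $\Omega=d\eta_V$. The Leray class of $\Omega$ is the cocycle given by the restrictions of $\eta_V-\eta_{V'}$ to the fibres. The restriction of $2\pi i\,\eta_V$ is a primitive, and changing the primitives changes the cocycle by a coboundary.

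Take in particular $A_V=\int_{t_0}^t\varphi\,dt$, where $t_0$ is the singular point if $V$ contains one. The integral converges, has the same monodromy as $\varphi$, and is holomorphic in the parameters. Its derivative along the family is a primitive of $\delta\varphi\,dt$. Any other choice of such primitives again changes the cocycle by a coboundary. ∎

## 3. Proof of Theorem A

In Steps 1–5 we assume only (E1) and (E2).

### Step 1. The recursion

Write $h=(f,g)-(E_4,E_6)=\sum h_{i,j}r^is^j$. At the centre, $(du,dv)$ is the basis dual to $(\ell,L)$. Hence the part of $\mathcal D(u_+,v_+)$ that is linear in $h$ is $\theta h_+$. The operator $h\mapsto s\partial_sh-\theta h_+$ multiplies $r^is^j$ by $\min(i,j)$. So (2) implies
$$h_{i,j}=\frac1{\min(i,j)}\,[r^is^j]\big(\mathcal D(u_+,v_+)-\theta h_+\big)\qquad(i,j\ge1).\tag{6}$$

The right side is at least quadratic in $h$, so it involves only coefficients of total degree less than $i+j$. The coefficients with $ij=0$ are the boundary data. This proves uniqueness and the assertion about the coefficient ring. Existence is proved in Step 3.

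### Step 2. A vector field on Weierstrass equations

Consider pairs of Laurent polynomials
$$f=\sum_{|k|\le4}f_kt^k,\qquad g=\sum_{|k|\le6}g_kt^k$$
close to the constant pair $(E_4,E_6)$. Then $\varphi(f,g)$, $u(f,g)$ and $v(f,g)$ are holomorphic on an annulus around $|t|=1$. Write $[\ ]_0$ for the constant term of a Laurent series, and a subscript $+$ for the part with strictly positive powers of $t$.

Let $\mathcal S$ be the set of pairs with $[\varphi]_0=(1,\tau)$. By the implicit function theorem, the twenty nonconstant coefficients are coordinates on $\mathcal S$. On $\mathcal S$ we have $[v]_0=0$. Using Lemma 1, define
$$Y=\mathcal D(u_+,v_+)=-\mathcal D(u-u_+,\,v-v_+).\tag{7}$$

We claim that $Y$ is a vector field on $\mathcal S$. Write $v=\sum v_kt^k$.

* In the first expression, the only terms that could lie below the allowed range are $t^{-5}$ in the $f$-component and $t^{-7}$ in the $g$-component. Their coefficients are $(2-\frac63)g_{-6}v_1=0$ and $(3-\frac34\cdot4)f_{-4}^2v_1=0$.
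* In the second expression, $v-v_+$ has only negative powers. The only terms that could lie above the allowed range are $t^5$ and $t^7$, and they cancel in the same way.
* By (5), the variation of $\varphi$ along $Y$ is $\theta$ of a Laurent series. So $[\varphi]_0$ is preserved.

This proves the claim.

### Step 3. Existence and convergence

Let $w_\nu$ be the twenty coordinates on $\mathcal S$. Call the exponent $n_\nu$ of $t$ the *charge* of $w_\nu$. The field $Y$ is invariant under rotations of $t$, so every monomial in its component $Y_\nu$ has total charge $n_\nu$.

If all coordinates of positive charge vanish, then $u_+=v_+=0$, so $Y=0$. If all coordinates of negative charge vanish, then the equation of $\mathcal S$ forces $(f_0,g_0)=(E_4,E_6)$, and (7) gives $Y=-\mathcal D(1,0)=\theta(f,g)$.

Put $m_\nu=\max(n_\nu,0)$. It follows that every monomial of $Y_\nu-m_\nu w_\nu$ contains variables of both signs. The positive charges in such a monomial therefore add up to at least $m_\nu+1$.

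Substitute $w_\nu=\varepsilon^{m_\nu}x_\nu$. The equation
$$\varepsilon\,\frac{dw}{d\varepsilon}=Y(w)\tag{8}$$
becomes $dx/d\varepsilon=H(\varepsilon,x)$, with $H$ holomorphic at $\varepsilon=0$. This holds whenever the $x_\nu$ of negative charge are small.

The differential equations in (2) are invariant under rescaling $r$, so we may assume that $a_n,b_n$ are small for $n\ge1$. This only rescales $t$ and $\varepsilon$, and it does not change $\Omega$. Solve for $x(\varepsilon)$ with initial values $a_n,b_n$ in charge $-n$ and $a_n',b_n'$ in charge $n$.

With $r=t^{-1}$ and $s=\varepsilon t$, the result is a pair of convergent series in $r,s$ with the boundary values in (2). We have $\varepsilon\partial_\varepsilon=s\partial_s$ and $t\partial_t=s\partial_s-r\partial_r$, and the two meanings of $+$ agree. So (8) is (2). This proves part 1 and the first sentence of part 2.

### Step 4. The periods along the flow

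Let $R,R'$ be the two rational elliptic surfaces. Assume for now that each has twelve nodal fibres, and write $X_\varepsilon=X(F,G)$.

As $\varepsilon\to0$, the part of $X_\varepsilon$ over $|t|\le1$ converges, together with its 2-form, to the complement in $R$ of a tubular neighbourhood of $E_\tau$. In the coordinate $s$, the part over $|s|\ge\eta$ converges in the same way to a part of $R'$, for small fixed $\eta>0$. Thus $X_\varepsilon$ is a K3 surface with 24 nodal fibres for small $\varepsilon\neq0$.

*The marking.* Let $\gamma_1,\gamma_2$ be the fibre cycles that define $\alpha,\beta$. Let $e_1,e_2$ be the tori they sweep out over $|t|=1$. Since $\varphi(F,G)\,dt=\varphi(f,g)\,dt/t$, the periods of $\Omega$ on these tori are $[\varphi]_0=(1,\tau)$.

A class in the lattice $\mathsf E_8(-1)$ of $R$ is orthogonal to $E_\tau$, so it is represented by a cycle over $|t|<1$. Choose such lifts for a basis, and do the same for $R'$. This gives two orthogonal copies of $\mathsf E_8(-1)$ in $T$, both orthogonal to $e_1,e_2$.

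On each side the vanishing cycles generate $H_1(E_\tau,\mathbb Z)$. Hence $\gamma_1$ and $\gamma_2$ bound on both sides. The resulting closed cycles meet $(e_1,e_2)$ in $(0,\pm1)$ and $(\pm1,0)$. So $e_1,e_2$ span a primitive isotropic plane in the orthogonal complement of the two copies of $\mathsf E_8(-1)$. That complement is even unimodular of signature $(2,2)$, so $e_1,e_2$ extend to hyperbolic bases.

Continuing this marking in $\varepsilon$, we can write
$$[\Omega]=\omega\big(\tau,z(\varepsilon),z'(\varepsilon),\rho(\varepsilon)\big).$$

*The derivative.* By (5) and (7), the variation of $\varphi(f,g)\,dt/t$ along $Y$ has the primitives
$$u_+\,\ell\varphi+v_+\,L\varphi\quad\text{on }|t|\le1,\qquad (u_+-u)\,\ell\varphi+(v_+-v)\,L\varphi\quad\text{on }|t|\ge1.$$
They are single-valued sections, because $\ell\varphi$ and $L\varphi$ have the same monodromy as $\varphi$. By Lemma 1, their difference on the annulus is the constant $-(1,\tau)$.

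On a fibre, this constant class is Poincaré dual to $\pm(\gamma_2-\tau\gamma_1)$. Its Mayer–Vietoris coboundary is therefore dual to $\pm(e_2-\tau e_1)$. Lemma 2 gives
$$2\pi i\,\varepsilon\frac{d[\Omega]}{d\varepsilon}=\pm(e_2-\tau e_1)=\pm\,\partial_\rho\omega .$$

Hence $z(\varepsilon)$ and $z'(\varepsilon)$ are constant, and $\rho=\pm\frac1{2\pi i}\log\varepsilon+\text{const}$. The sign is $+$, because $\operatorname{Im}\rho$ stays positive as $\varepsilon\to0$. Thus
$$p=\kappa\,\varepsilon\tag{9}$$
for a constant $\kappa\ne0$ that depends on the boundary data.

*The constants $z(\varepsilon)$ and $z'(\varepsilon)$.* We compute these at $\varepsilon=0$. The limiting form on $R$ has a simple pole along $E_\tau$, with residue $\pm dx/(4\pi^2iy)$.

Modulo the fibre class, $\mathsf E_8(-1)$ is generated by differences of sections. To move such a difference off $E_\tau$, remove small discs around its two points on $E_\tau$, and join the boundary circles by a tube along a path in $E_\tau$. The form vanishes on algebraic curves, and the tube contributes $\pm\int dx/(2\pi y)$ along the path. By (E2), we get $z(\varepsilon)\equiv\pm z$ modulo $\mathsf E_8+\tau\mathsf E_8$.

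Change the sign of the marking of $\mathsf E_8$ if necessary, and change the lifts by multiples of $e_1,e_2$. Then $z(\varepsilon)=z$. In the same way we arrange $z'(\varepsilon)=z'$.

### Step 5. The constant $\kappa$

The quadratic invariant of the octic $F=\sum f_kt^{k+4}$ is
$$I_8=f_0^2-\tfrac52f_1f_{-1}+5f_2f_{-2}-\tfrac{35}2f_3f_{-3}+140f_4f_{-4}.$$

Put $D_0=1728\Delta$. By (1), the coefficients of $s$ in $u_+$ and $v_+$ are
$$u_{0,1}=\frac{3E_4^2a_1'-2E_6b_1'}{12D_0},\qquad v_{0,1}=\frac{2E_4b_1'-3E_6a_1'}{6D_0}.$$
The coefficient of $rs$ in (2) gives
$$f_{1,1}=5a_1u_{0,1}+\tfrac53b_1v_{0,1},\qquad g_{1,1}=7b_1u_{0,1}+\tfrac{21}4E_4a_1v_{0,1}.\tag{10}$$
Let $N,N'$ be the numbers defined in (E3). Then
$$I_8(F,G)=E_4^2+\big(2E_4f_{1,1}-\tfrac52a_1a_1'\big)\varepsilon+O(\varepsilon^2)=E_4^2+\frac{5NN'}{18D_0}\,\varepsilon+O(\varepsilon^2).\tag{11}$$

By Step 4, this equals $\widehat I_8(\tau,z,z',\rho)$. The zeroth Fourier–Jacobi coefficient of $\widehat I_8$ depends only on $\tau$, so it is $E_4^2=1+480e^{2\pi i\tau}+\cdots$.

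The first coefficient is a holomorphic Jacobi form of weight 8 and index 1 for the unimodular lattice $\mathsf E_8^2$. By the theta decomposition, it is a constant multiple of $\Theta(\tau,z)\Theta(\tau,z')$. The symmetry $\tau\leftrightarrow\rho$ shows that the constant is $480$. Comparing with (11) and using (9), we obtain
$$NN'\,\varepsilon=1728^2\,\Delta(\tau)\,\Theta(\tau,z)\,\Theta(\tau,z')\,p.\tag{12}$$

This identity is unchanged by the rescaling made in Step 3. Under (E3) it reads $\varepsilon=\Delta p$. This proves part 2 when $R$ and $R'$ have only nodal fibres.

### Step 6. Conclusion

In the nodal case, part 2 gives $I(F,G)=\widehat I(\tau,z,z',\rho)$ for small $p$. This is an identity of power series in $p$. The right side is holomorphic on the disc
$$|p|<\exp\Big(-\pi\,\frac{|\operatorname{Im}z|^2+|\operatorname{Im}z'|^2}{\operatorname{Im}\tau}\Big),$$
which contains every value of $p$ allowed by the period domain. This proves part 3 in the nodal case.

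Now take arbitrary E-string pairs. Perturb their nonconstant coefficients so that all singular fibres become nodal. By simultaneous resolution, the vectors in (E2) can be chosen to converge to $z$ and $z'$. Rescaling $r$ and $s$ by factors that tend to 1 restores (E3).

Each coefficient of $I(F,G)$ is a polynomial in the boundary data, and each Fourier–Jacobi coefficient of $\widehat I$ is continuous. So part 3 passes to the limit.

For small $\varepsilon\ne0$, the pair $(F,G)$ therefore has the same invariants as the Weierstrass pair with period vector $\omega(\tau,z,z',\rho)$. The latter is stable, so the two pairs lie in one $\mathrm{SL}_2$-orbit. This proves part 2 in general. ∎

## 4. Consequences

### 4.1 The Hashimoto–Ueda family and explicit boundary data

Assume $E_4(\tau)E_6(\tau)\ne0$. The pair $(a',b')=(E_4,\,E_6-864s)$ has a fibre of type $\mathrm{II}^*$, and it is an E-string pair for $z'=0$. The second expression in (7) shows that the flow preserves the conditions $\deg F\le4$ and $\deg G\le7$. So the case $z'=0$ of Theorem A is the inverse period map of the Hashimoto–Ueda family.

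Take $z$ general. A translation of $t=1/r$ preserves $N$, so we may assume $a_1=0$. Translate $t$ by a further $O(\varepsilon)$ to remove the cubic term of $F$. The leading coefficient of $G$ is $-864\lambda$, where $\lambda=\varepsilon+O(\varepsilon^2)$. The pair $\big(\lambda^4F(t/\lambda),\lambda^6G(t/\lambda)\big)$ is in Sakai's normal form. Its coefficients of $t^{4-n}$ and $t^{6-n}$ are
$$(\Delta p)^n\big(a_n+O(p)\big),\qquad(\Delta p)^n\big(b_n+O(p)\big).$$

Sakai's coefficients have expansions of the same shape, with leading terms the Eguchi–Sakai Jacobi forms $a_n^{\rm ES},b_n^{\rm ES}$ [S1, §5]. By [CMW3, Theorem 3.7], his equation has the same period point as ours. So the two differ by a weighted rescaling, which tends to the identity by comparison in weights 4 and 6. Hence
$$a(r)=12\sum_na_n^{\rm ES}(\tau,z)\,r^n,\qquad b(r)=216\sum_nb_n^{\rm ES}(\tau,z)\,r^n\tag{13}$$
is an E-string pair for general $(\tau,z)$.

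These Jacobi forms are given in closed form in [S2, §2.2]. For example, $a_1^{\rm ES}=0$ and $b_1^{\rm ES}=-4\Theta/E_4$. With the data (13), part 3 of Theorem A becomes an identity of meromorphic functions of $(\tau,z,z')$ at each order in $p$. The identification (13) is our only use of [CMW3].

For example, write $\Theta=\Theta(\tau,z)$ and $\Theta'=\Theta(\tau,z')$. Then (10) gives
$$f_0=E_4+240\,\frac{\Theta\Theta'}{E_4}\,p+O(p^2),\qquad g_0=E_6-504\,\frac{E_6\Theta\Theta'}{E_4^2}\,p+O(p^2).$$
At $z=z'=0$ these are the first terms of $E_4(\tau)E_4(\rho)$ and $E_6(\tau)E_6(\rho)$, the known coefficients of the Inose family.

### 4.2 From modular forms to invariants

**Corollary.** *A modular form of weight $k$ for $\mathrm O^+(T)$ is determined by its Fourier–Jacobi coefficients of index at most $k/2$. Hence (6) and finite linear algebra express any such form, for example any Eisenstein series, as a polynomial in the Weierstrass coefficients.*

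*Proof.* Let $I\ne0$ be an invariant of weight $k$. Each of its monomials has total charge zero. The absolute value of the charge of each variable is at most its weight. So the sum $d$ of the positive charges in a monomial is at most $k/2$.

Take $d$ minimal. The coefficient of $\varepsilon^d$ in $I(F,G)$ is the corresponding part of $I$, evaluated on the boundary data. By weighted homogeneity, it is nonzero for general $\tau$ and general data satisfying (E1). By Step 4, the Fourier–Jacobi coefficient of $\widehat I$ of index $d$ is nonzero. ∎

## 5. Proof of Theorem B

The general surface in this family has a fibre of type $\mathrm I_1^*$, which we place at $t=\infty$. In this section primes denote $\partial_t$, and $\tau=\beta/\alpha$ is the modulus of the fibre over $t$. Put
$$D=F^3-G^2,\qquad J=3GF'-2FG'.$$
Then $F,G,D$ have degrees $6,9,17$. By (4), $J/D=2\pi i\,\alpha^2\tau'$, which has order $t^{-4}$ at infinity. So $J$ has degree 13.

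### Step 1. The meaning of $\sigma$

Near $t=\infty$, choose the basis of cycles so that $\alpha$ changes sign under monodromy. Then $\zeta=e^{\pi i\tau}$ satisfies $\zeta^2=k/t+O(t^{-2})$ with $k\ne0$, and
$$\int_\infty^t\alpha\,dt=\sigma_0\,\zeta+O(\zeta^3).\tag{14}$$
We show that $\sigma_0$ is a constant multiple of $\sigma$.

By Tate's algorithm, the surfaces with an $\mathrm I_1^*$ fibre at infinity are
$$y^2=x^3+k_2x^2+k_4x+k_6,\qquad\deg k_2=3,\quad\deg k_4\le5,\quad\deg k_6=8.$$
Let $\gamma$ and $h$ be the leading coefficients of $k_2$ and $k_6$. Up to constant factors, $\alpha\sim(\gamma t^3)^{-1/2}$ and $\zeta^2\sim h/(\gamma^3t)$. So $\sigma_0^2$ is a constant multiple of $\gamma^2/h$.

Let $\omega$ be the period of such a K3 surface. For $n=5,13$, let $L_n$ be the even unimodular lattice obtained by gluing $T_5$ to $\mathsf D_n(-1)$. Then $L_5\cap\omega^\perp$ is the frame lattice of the fibration, and $\mathsf D_5$ is an irreducible component of its root system. Hence every root of $L_5\oplus\mathsf E_8(-1)$ orthogonal to $\omega$ lies in $T_5$ or in its complement.

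The same holds in $L_{13}$. Any other root orthogonal to $\omega$ would be $(\lambda,d)$, with $d\in\mathsf D_{13}^\vee$ and $0<d^2<2$. Then $d$ is a unit vector, so $\lambda$ has norm $-1$ and has order two in $T_5^\vee/T_5=\mathbb Z/4$. Gluing $\lambda$ to a unit vector of $\mathsf D_5^\vee$ gives a root of the frame lattice that is neither in $\mathsf D_5$ nor orthogonal to it. This is a contradiction.

So $\Psi_{152}$ and $\Psi_{168}$ have the same divisor near $\omega$. Their quotient is invariant under $\mathrm O^+(T_5)$, which is generated by the discriminant kernel and $-1$. By algebraicity of the period map, it is a rational function of $k_2,k_4,k_6$. Nonminimal equations have codimension at least two, so this function has no zeros or poles on $\gamma h\ne0$. It is therefore a constant times $\gamma^ih^j$.

Each of the substitutions $k_n\mapsto\mu^nk_n$ and $k_n(t)\mapsto k_n(\mu t)$ multiplies the periods by $\mu^{-1}$. Hence $2i+6j=3i+8j=-16$, so $(i,j)=(16,-8)$. This proves the claim.

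Multiplying $\sigma$ by a constant only rescales $t$ in Theorem B. So we take $\sigma=\sigma_0$.

### Step 2. Critical values as coordinates

A very general surface in the family has no other reducible fibre. So it is determined by the map $F^3/D:\mathbb P^1\to\mathbb P^1$ together with the pole $\infty$.

The critical points of this map that do not lie over $0,1,\infty$ are roots of $J$. By Riemann's existence theorem, the branch points determine the map up to finitely many choices. The family has 13 moduli. Hence, at a general point:

* $J$ has 13 distinct roots $t_1,\dots,t_{13}$, and none of them is a root of $FGD$;
* the critical values $\tau_i=\tau(t_i)$ are local coordinates on the tube domain.

The definition of $J$ and the identity $GJ=FD'-3F'D$ now show that $F,G,D$ have simple and pairwise distinct roots. They also give
$$3F'/F=2G'/G=D'/D\qquad\text{at each }t_i.\tag{15}$$

Choose $F,G$ locally holomorphic in $Z$, with $[\Omega]=\omega(Z)$. We may still make affine changes of $t$ that depend on $Z$, rescaling $F,G$ so that $\Omega$ is unchanged.

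Lift a tangent vector $\delta$ of the tube domain to
$$\widetilde\delta=\delta-w_\delta\,\partial_t,\qquad w_\delta=\frac{\delta\tau}{\tau'}=\frac{3G\,\delta F-2F\,\delta G}{J}.$$
This field kills $\tau$ and is tangent to the loci $F=0$, $G=0$ and $D=0$. At infinity, $w_\delta=O(t)$. Write $\partial_i=\partial/\partial\tau_i$ and $w_i=w_{\partial_i}$. The only finite pole of $w_i$ is $t_i$, with residue $c_i=1/\tau''(t_i)\ne0$. Put $b_i=c_iD'(t_i)/D(t_i)$.

### Step 3. The eigenvalues of $P$ are the $t_i$

Let $\langle\delta,\delta\rangle=0$, and restrict the family to the line $Z+s\delta$. Then $\omega(Z+s\delta)$ is affine in $s$. Take local primitives $A_V=(A_1,A_2)$ as in the proof of Lemma 2.

The second $s$-derivative of their cocycle is a coboundary $k_V-k_{V'}$, with $k_V\in\mathbb V(V)$. On flat sections, $\widetilde\delta$ acts as $\partial_s$. So at $s=0$ the sections $\widetilde\delta^{\,2}A_V-k_V$ glue, and
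$$H(t)=\det\big(\varphi,\ \widetilde\delta^{\,2}A_V-k_V\big)$$
is a single-valued function. It is holomorphic away from the singular fibres and the $t_i$.

Put $B=A_2-\tau A_1$. For fixed $s$ we have $dB=-A_1\,d\tau$. Also $\det(\varphi,\widetilde\delta^{\,2}A_V)=\alpha\,\widetilde\delta^{\,2}B$. We examine the three kinds of special points.

*At a nodal fibre.* Take $\alpha$ to be the period of the vanishing cycle, and use $(q,s)$ as coordinates, where $q=e^{2\pi i\tau}$. Then $A_1$ is holomorphic and vanishes at $q=0$, so $B$ is holomorphic. Also $k_V=(0,\text{const})$. Hence $H$ is holomorphic there.

*At $t_i$.* We have $\widetilde\delta B=\partial_sA_2-\tau\,\partial_sA_1$. So $\widetilde\delta^{\,2}B$ equals $-w_\delta\,\alpha\,\partial_s\tau$ plus a holomorphic function. Hence $H$ has at most a simple pole, with residue $-\kappa_i(\delta\tau_i)^2$, where $\kappa_i=c_i\,\alpha(t_i)^2\ne0$.

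*At infinity.* Here $k_V=0$. By (14), $B=-\sigma\zeta/(\pi i)+O(\zeta^3)$ and $\alpha=-\frac{\sigma\zeta}{2t}(1+O(t^{-1}))$. Hence
$$H=\frac{k\,\sigma\,\delta^2\sigma}{2\pi i\,t^2}+O(t^{-3}).$$

It follows that $H=-\sum_i\kappa_i(\delta\tau_i)^2/(t-t_i)$. Comparing expansions at infinity gives, for every null vector $\delta$,
$$\sum_i\kappa_i(\delta\tau_i)^2=0,\qquad\sum_it_i\kappa_i(\delta\tau_i)^2=-\frac{k\sigma}{2\pi i}\,\delta^2\sigma.$$

A quadratic form that vanishes on the null cone is a multiple of $\langle\,,\rangle$. So the first identity shows that $\langle\,,\rangle$ is proportional to $\sum\kappa_i\,d\tau_i^2$. The second shows that $\operatorname{Hess}\sigma$ has eigenvectors $\partial_iZ$, with eigenvalues given by one nonconstant affine function of the $t_i$. The same then holds for $P$.

We now fix the affine coordinate $t$ so that
$$P\,\partial_iZ=t_i\,\partial_iZ.\tag{16}$$
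In particular, $J$ is proportional to $\det(t-P)$.

### Step 4. The fields $w_j$ in this coordinate

The product $\alpha^{12}D$ is a function of $\tau$. So the Lie derivative along $\widetilde\partial_j$ multiplies $\varphi\,dt$ by
$$r_j=-w_j'-\tfrac1{12}\widetilde\partial_j\log D=\frac{c_j}{(t-t_j)^2}+\frac{b_j}{12(t-t_j)}+\partial_j\log\sigma.\tag{17}$$
The second equality follows by comparing principal parts at $t_j$, the only pole, and using (14) at infinity.

Let $i\ne j$. The commuting fields $\widetilde\partial_i$ and $\widetilde\partial_j$, applied in succession, multiply $\varphi\,dt$ by
$$r_{ij}=\widetilde\partial_ir_j+r_ir_j=\widetilde\partial_jr_i+r_ir_j.$$
At $t_i$, the principal part of $\widetilde\partial_ir_j$ is $-c_ir_j'(t_i)/(t-t_i)$. So the principal part of $r_{ij}$ is $r_j(t_i)$ times that of $r_i$. The symmetric statement holds at $t_j$, and there are no other poles. Hence
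$$r_{ij}=r_j(t_i)\,r_i+r_i(t_j)\,r_j+C,$$
with $C$ independent of $t$.

The operator $\widetilde\partial_i\widetilde\partial_j-r_j(t_i)\widetilde\partial_i-r_i(t_j)\widetilde\partial_j-C$ therefore sends each $A_V$ to a section of $\mathbb V$. By Lemma 2, the corresponding operator on the tube domain kills $\omega(Z)$. Pairing with $e$ gives $C=0$. Thus
$$\partial_i\partial_jZ=r_j(t_i)\,\partial_iZ+r_i(t_j)\,\partial_jZ.\tag{18}$$

Write $\partial_i\nabla\sigma=s_i\,\partial_iZ$, so that $t_i=\sigma s_i-\frac12\langle\nabla\sigma,\nabla\sigma\rangle$. Equality of mixed derivatives and (18) give $\partial_js_i=(s_j-s_i)r_j(t_i)$. Also $\frac12\partial_j\langle\nabla\sigma,\nabla\sigma\rangle=s_j\,\partial_j\sigma$. Therefore
$$\partial_jt_i=(t_j-t_i)\big(r_j(t_i)-\partial_j\log\sigma\big)=-\frac{c_j}{t_i-t_j}-\frac{b_j}{12}.$$

On the other hand, $\widetilde\partial_j$ is regular at $t_i$ and kills $\tau$, so it is tangent to the critical locus $t=t_i$. This gives $\partial_jt_i=-w_j(t_i)$.

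The function $w_j-c_j/(t-t_j)$ is affine in $t$, and it takes the value $b_j/12$ at twelve points. Hence
$$w_j=\frac{c_j}{t-t_j}+\frac{b_j}{12}.\tag{19}$$

### Step 5. Recovering $F$ and $G$

Equality of the mixed derivatives of $\log(F^3/G^2)$ gives $\partial_j(J/FG)=(w_jJ/FG)'$. Equivalently,
$$\partial_j\log J=w_j'+w_j\frac{J'}{J}+\widetilde\partial_j\log(FG).$$
By (15), the last term equals $-\frac56b_j/(t-t_j)$ plus a constant.

Insert (19) and $J'/J=13t^{-1}+p_1t^{-2}+\cdots$. The coefficients of $t^{-1}$ and $t^{-2}$ give
$$-\partial_jp_1=\tfrac14b_j,\qquad-\tfrac12\partial_jp_2=12c_j+\tfrac1{12}p_1b_j-\tfrac56t_jb_j.$$
Hence
$$b_j=-4\,\partial_jp_1,\qquad c_j=-\tfrac1{72}\big(3\,\partial_jp_2+(20t_j-2p_1)\,\partial_jp_1\big).$$

Pair (3) with the basis vectors $\partial_jZ$ and use (16). We find that a polynomial $\widetilde F$ satisfies (3) if and only if
$$3\widetilde F'(t_j)\,c_j=\widetilde F(t_j)\,b_j\qquad(j=1,\dots,13).$$
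By (15), this says that $\widetilde F'F-\widetilde FF'$ vanishes at all 13 points. If $\deg\widetilde F\le6$, this Wronskian has degree at most 10. So the solutions of degree at most 6 are exactly the multiples of $F$.

Next suppose that $3\widetilde GF'-2F\widetilde G'=\lambda J$. Then $(\widetilde G-\lambda G)^2/F^3$ is constant. Since $F$ has simple roots, $\widetilde G=\lambda G$.

Finally, $\deg D<18$, so the leading coefficients satisfy $F_6^3=G_9^2$. A rescaling $(F,G)\mapsto(\mu^2F,\mu^3G)$ therefore makes both polynomials monic, and it does not change the surface. This proves Theorem B. ∎
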